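\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Om}{\Omega}
\newcommand{\B}{{\mathcal B}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\begin{document}

\title[Large isoperimetric regions]{Large isoperimetric regions in products and in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed Riemannian manifold and let $M$ have bounded geometry and Yu's property A, as every homogeneous space does. We prove that all isoperimetric regions of large perimeter in $X\times M$ are of the form $X\times\Om$. The isoperimetric regions of $M$ need not be known, and they may be singular. An example built from expanders shows that property A cannot be dropped. We then study the factor $\Om$ when $M$ is a symmetric space of noncompact type and higher rank. We prove that its isoperimetric profile is $hv+(\kappa+o(1))\,v/(\log v)^2$, where $\kappa$ is given by the first Dirichlet eigenvalue of a section of the Weyl chamber, and that the corresponding eigenfunction describes how the volume of a large isoperimetric region is distributed.
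\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}
Let $M$ be a complete Riemannian manifold. Write $|E|$ for the volume of a set and $P(E)$ for its perimeter. The \textbf{isoperimetric profile} of $M$ is $I_M(v)=\inf\{P(E):|E|=v\}$, and a set attaining this infimum is an \textbf{isoperimetric region}. Sets that differ by a null set are identified.
\end{defn}

Let $X$ be a closed connected Riemannian manifold. Gonzalo \cite{Go} and Ritor\'e and Vernadakis \cite{RV} proved that an isoperimetric region of large volume in $X\times\R^n$ is the product of $X$ with a ball. This says two things: the compact factor splits off, and what remains has a definite shape. We take up both questions when $\R^n$ is replaced by a space whose isoperimetric regions are not known.

\begin{defn}
A complete connected manifold has \textbf{bounded geometry} if its injectivity radius is positive and its curvature tensor is bounded together with each covariant derivative. It has \textbf{property A} if for every $\varepsilon>0$ there are a radius $\rho=\rho(\varepsilon)$, points $z_j$ at mutual distances at least $1$, and Lipschitz functions $\eta_j\geq0$ supported in the balls $B(z_j,\rho)$, such that
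\[ \sum_j\eta_j^2=1,\qquad \sum_j|\nabla\eta_j|^2\leq\varepsilon\; . \]
\end{defn}

This is Yu's property A \cite{Yu} for a net in the manifold. One passes from its $\ell^2$ formulation \cite[Chapter 4]{NY} to the above by interpolating with a partition of unity and normalizing. Our main result is the following.

\begin{thm}\label{split}
Let $M$ have dimension $d\geq2$, bounded geometry and property A. Let $\pi:Y\to M$ be the projection of $Y=X\times M$, or any Riemannian submersion with totally geodesic fibers isometric to $X$. There is a number $p_0$ such that, whenever $I_M(v)>p_0$,
\[ I_Y\big(|X|\,v\big)=|X|\,I_M(v)\; , \]
and the isoperimetric regions of volume $|X|\,v$ in $Y$ are exactly the sets $\pi^{-1}(\Om)$ with $\Om$ isoperimetric of volume $v$ in $M$. In particular, every isoperimetric region in $Y$ of perimeter greater than $|X|\,p_0$ has this form.

The number $p_0$ depends only on $X$, the bounds on the geometry of $M$, and the function $\rho(\varepsilon)$.
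\end{thm}

\begin{cor}\label{examples}
\emph{(a)} Let $M$ be a homogeneous manifold whose volume growth is faster than linear, or a regular covering of a closed manifold whose deck group is amenable, hyperbolic or linear, and not virtually cyclic. Then all isoperimetric regions of large volume in $X\times M$ are of the form $X\times\Om$.

\emph{(b)} Let $M$ be closed and connected, of dimension $d\geq2$, and let $\varepsilon X$ be $X$ with lengths multiplied by $\varepsilon\leq1$. There is a constant $C=C(X,M)$ such that all isoperimetric regions in $\varepsilon X\times M$ with volume fraction in $[C\varepsilon^d,1-C\varepsilon^d]$ are of the form $\varepsilon X\times\Om$.
\end{cor}

Duzaar and Steffen \cite{DS} treated $X\times\R$, and Pedrosa and Ritor\'e \cite{PR} the product of a circle with a space form. The proofs for $X\times\R^n$ in \cite{Go,RV} symmetrize along the Euclidean factor and compare with the known solution; the analogous result for real hyperbolic space is stated in \cite{Go}. Products of two closed manifolds with one small factor are studied in \cite{Ve,RVJ}. Theorem~\ref{split} uses no symmetry, no model solution and no regularity theory. Combined with Kalaj's theorem \cite{Ka}, it shows that large isoperimetric regions in the product of $X$ with any noncompact symmetric space of rank one are $X\times(\mbox{ball})$. Combined with \cite{EM}, it determines those of $X\times{\rm Nil}_3$. Some hypothesis like property A is necessary.

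\begin{thm}\label{expander}
There are a surface $M$ of bounded geometry, a circle $X$ and volumes $v_j$, such that $I_M(v_j)\to\infty$ and $I_{X\times M}(|X|\,v_j)<|X|\,I_M(v_j)$.
\end{thm}

We turn to the shape of $\Om$. The isoperimetric problem in noncompact symmetric spaces was raised by Hsiang and Hsiang \cite{HH,Hs}, who treated products of real hyperbolic spaces. Rank one is settled in \cite{Ka}. In higher rank the Cheeger constant is known \cite{Wa}, and it gives the leading term of the profile. We find the next term, which is the first one that depends on the shape of the region.

\begin{defn}
Let $M=G/K$ be a symmetric space of noncompact type and rank $r\geq2$, with base point $o$ and open Weyl chamber $\fa^+\subset\fa$. The \textbf{vector distance} is defined by $\vec d(go,g\exp(\xi)o)=\xi$ for $\xi\in\overline{\fa^+}$. Let $\omega=\sum m_\alpha\alpha$ be the sum of the positive roots counted with multiplicity, and let $h=|\omega|$, which is the Cheeger constant. Consider the simplex
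\[ \Delta=\{\xi\in\fa^+:\omega(\xi)=1\}\; . \]
Let $\lambda$ be its first Dirichlet eigenvalue and $\phi>0$ the eigenfunction with $\int_\Delta\phi^2=1$. Put $\kappa=2\lambda/h$.
\end{defn}

\begin{thm}\label{profile}
As $v\to\infty$,
\[ \frac{I_M(v)}{v}=h+\frac{\kappa}{(\log v)^2}+O\left(\frac{\log\log v}{(\log v)^3}\right) . \]
The mean curvature of the boundary of every isoperimetric region of volume $v$ has the same expansion.
\end{thm}

For $SL(3,\R)/SO(3)$ one has $\kappa=3\pi^2h/2$. Geodesic balls miss even the order of the second term: by Laplace's method theirs is $(r-1)h/(2\log v)$. The relevant balls are those of the polyhedral Finsler metric $\omega\circ\vec d$ (see \cite{KL}). The one of radius $L$ has volume comparable to $L^{r-1}e^L$.

\begin{thm}\label{shape}
Given $\tau>0$ there is a constant $C$ with the following property. Every isoperimetric region $E\subset M$ of sufficiently large volume $v$ contains at most $(\log v)^C$ disjoint sets $E_j$, of total volume at least $(1-\tau)v$, for which there are points $p_j$ such that:
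\begin{enumerate}
\item $\omega\big(\vec d(p_j,x)\big)\leq\log v+C\log\log v$ for all $x\in E_j$.
\item If $x$ is uniformly distributed in $E_j$, the law of $\vec d(p_j,x)/\log v$ is within Prokhorov distance $\tau$ of the probability measure with density $\phi^2$ on $\Delta$.
\end{enumerate}
\end{thm}

For a geodesic ball the corresponding law tends to a Dirac mass. By Corollary~\ref{examples}, Theorems \ref{profile} and \ref{shape} also describe the large isoperimetric regions of $X\times M$. We do not prove that one point $p_j$ suffices, nor that these regions are invariant under a conjugate of $K$.

The paper has two independent parts. In Section~\ref{sec-concavity} we replace a subset of $Y$ by its density along the fibers, and its perimeter by a functional modelled on Bobkov's \cite{Bo}; compare the product theorems in \cite{Ros}. This functional is concave in certain directions. Section~\ref{sec-estimates} shows that a large boundary can absorb a change of volume at almost no second order cost. These two facts give Theorem~\ref{split} in Section~\ref{sec-split}. Theorem~\ref{expander} is proved in Section~\ref{sec-surface}. In Section~\ref{sec-calibration} we solve a weighted problem in a flat, and in Section~\ref{sec-slices} we cut an arbitrary set into pieces of flats. There we use the method of refinements of Christ \cite{Ch} and Tao and Wright \cite{TW}, together with a lemma from the Appendix. Theorems \ref{profile} and \ref{shape} are proved in Section~\ref{sec-main}.

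\section{Concavity formula}\label{sec-concavity}

In this section and the next two we keep the hypotheses of Theorem~\ref{split}. After a rescaling, the injectivity radius of $M$ is at least $10$. We divide volumes and perimeters in $Y$ by $|X|$, so that the fibers carry probability measures. Constants $c,C>0$ depend only on $X$ and the bounds on the geometry, and $c(\rho),C(\rho)$ also on $\rho$.

Fix $\theta\in(1/2,1)$ with $\theta\geq1-1/\dim X$. The Sobolev--Poincar\'e inequality gives $a>0$ such that, if $\bar u$ is the average of $u$,
\begin{equation}\label{sobolev}
\int_X|\nabla u|\;\geq\; a\,\|u-\bar u\|_{L^{1/\theta}(X)}\; .
\end{equation}

\begin{defn}
A \textbf{density} is a compactly supported Lipschitz function $f:M\to[0,1]$. We associate to it
\[ q=f(1-f),\quad V=(\nabla f,\,a\,q^\theta),\quad \B(f;U)=\int_U|V|,\quad d\mu=\frac{q^2}{|V|}\,d\,{\rm vol}\; , \]
where $q^2/|V|=0$ if $q=0$. Put $\B(f)=\B(f;M)$ and $J(v)=\inf\{\B(f):\int f=v\}$.
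\end{defn}

The usual approximation of sets by smooth domains, and of these by functions of the signed distance, gives $J\leq I_M$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\Big(\int\eta\,q\Big)^2\;\leq\;\B(f;\operatorname{supp}\eta)\int\eta^2\,d\mu\; .
\end{equation}

\begin{lem}\label{average}
Let $E\subset Y$ have finite volume and perimeter, and let $f_E(y)$ be the measure of $E\cap\pi^{-1}(y)$. There are densities $f_k\to f_E$ in $L^1(M)$ with $\limsup\B(f_k)\leq P(E)$.
\end{lem}

\begin{proof}
Let $u:Y\to[0,1]$ be smooth with compact support, and let $f$ be its average on the fibers. Horizontal transport between totally geodesic fibers is an isometry, so $|\nabla f|\leq\int_X|\nabla^{\rm hor}u|$. Since $1/\theta<2$,
\[ \int_X|u-f|^{1/\theta}\;\geq\;\int_X(u-f)^2\;=\;q-\int_Xu(1-u)\; . \]
Apply (\ref{sobolev}) to the vertical gradient and use Minkowski's inequality on each fiber. The result is
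\[ \B(f)\;\leq\;\int_Y|\nabla u|+a\int_M\Big(\int_Xu(1-u)\Big)^\theta . \]
If $E$ is bounded, take $u_k\to\chi_E$ in $L^1$, supported in a fixed compact set, with $\int|\nabla u_k|\to P(E)$. The last term then tends to zero. A general $E$ is first approximated by bounded sets, in $L^1$ and in perimeter.
\end{proof}

\begin{lem}\label{concavity}
There are $t_0,\gamma>0$, depending only on $a$ and $\theta$, such that for every density $f$, every Lipschitz $\eta$ with $|\eta|\leq1$, and $|t|\leq t_0$,
\[ \B(f+t\eta q)+\B(f-t\eta q)\;\leq\;2\B(f)+2t^2\int\big(|\nabla\eta|^2-\gamma\,\eta^2\big)\,d\mu\; . \]
\end{lem}

\begin{proof}
Put $s=t\eta$ and $b=1-2f$, so $b^2=1-4q$. The function $f_t=f+sq$ is a density, with
\[ \nabla f_t=(1+sb)\nabla f+tq\nabla\eta,\qquad f_t(1-f_t)=q\,(1+sb-s^2q)\; . \]
Its associated vector is therefore $V_t=(1+sb)V+\big(tq\nabla\eta,\,aq^\theta e(s)\big)$, where
\begin{align*}
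e(s)&=(1+sb-s^2q)^\theta-1-sb\\
&=-(1-\theta)bs-\big(\theta q+\tfrac12\theta(1-\theta)b^2\big)s^2+O(|s|^3)\; .
\end{align*}
Use the inequality $|U+W|\leq|U|+\langle U,W\rangle/|U|+|W|^2/(2|U|)$ with $U=(1\pm sb)V$. When the two results are added, the terms $\langle\nabla f,\nabla\eta\rangle$ cancel. Where $q>0$ we get
\begin{multline*}
|V_t|+|V_{-t}|-2|V|\;\leq\;\frac{t^2q^2|\nabla\eta|^2}{(1-s^2b^2)|V|}\\
-\frac{a^2q^{2\theta}s^2}{|V|}\Big(2\theta q+(1-\theta)(2\theta-1)b^2+O(|s|)\Big) .
\end{multline*}
Where $q=0$ the left side vanishes. Since $b^2+4q=1$ and $1/2<\theta<1$, the last parenthesis has a positive lower bound for small $t_0$. Finally $q^{2\theta}\geq q^2$.
\end{proof}

\section{Estimates for almost minimizers}\label{sec-estimates}

Here we show that an almost minimizing density has many places where its integral can be adjusted. Fix a maximal set of points $y_i\in M$ at mutual distances at least $1$. The open balls $B_i=B(y_i,1)$ cover $M$, and the concentric balls $4B_i$ have bounded overlap. We need a standard fact about the profile.

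\begin{lem}\label{continuity}
There is $C_0$ such that $\hat I=\max(I_M,C_0)$ satisfies $|\hat I(w)-\hat I(w')|\leq C_0\,(t+t^{1-1/d})$, where $t=|w-w'|$.
\end{lem}

\begin{proof}
Let $|\Om|=w>w'$ and fix a small $\delta_0$. As long as some $B_i$ meets the set in a volume that is at least $\delta_0$, and at most the amount $t'$ still to be removed, delete that ball. Each deletion adds at most $C$ to the perimeter. Suppose that, when this stops, some $B_i$ still meets the set in volume at least $\delta_0$. By a covering argument, a ball of radius at most $\min(1,Ct'^{1/d})$ meets the set in volume exactly $t'$, and we delete it.

Otherwise the relative isoperimetric inequality in the $B_i$ shows that the current set $\Om'$ has $P(\Om')\geq c\,\delta_0^{-1/d}|\Om'|$. Replace it with disjoint balls of total volume $w'$ centered at points $y_i$, all but one of radius $1/2$. For small $\delta_0$ there is room for them, and their perimeter is at most $C(w'+1)\leq\frac12P(\Om')+C\leq\max(P(\Om'),2C)$.

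To increase the volume, do the same to the complement. The second alternative can then occur only if $M$ is compact.
\end{proof}

For the rest of the section, $f$ is a density with $\int f=v$ and $\B(f)\leq J(v)+1$.

\begin{lem}\label{local}
For all $y\in M$ and $\rho\geq1$ we have $\B\big(f;B(y,\rho)\big)\leq C(\rho)$.
\end{lem}

\begin{proof}
Let $\zeta$ be a $1$-Lipschitz cutoff, equal to $1$ on $B(y,\rho)$ and to $0$ outside $B(y,\rho+1)$. The density $g=(1-\zeta)f+\zeta\int\zeta f/\int\zeta$ has integral $v$, and $|\nabla g|\leq(1-\zeta)|\nabla f|+|\nabla\zeta|$. Hence $J(v)\leq\B(g)\leq\B(f)-\B(f;B(y,\rho))+C(\rho)$.
\end{proof}

\begin{defn}
Given a small $\delta>0$, the ball $B_i$ is \textbf{empty} if $\int_{3B_i}f<\delta$, \textbf{full} if $\int_{3B_i}(1-f)<\delta$, and \textbf{mixed} otherwise.
\end{defn}

\begin{lem}\label{mixed}
One can fix $\delta$, independently of $f$ and $v$, so that the number of mixed balls is at least $c\,I_M(v)-C$.
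\end{lem}

\begin{proof}
Let $k$ be that number and let $A$ be the union of the full balls. A point of $\partial A$ lies on the boundary of a full $B_i$ and inside some $B_j$ which is not full. Since $B_i\subset3B_j$, the ball $B_j$ is not empty either. Thus $P(A)\leq Ck$.

Let $B_i$ be empty and put $s=\sqrt\delta$. The set $3B_i\cap\{f>s\}$ has volume at most $s$. The coarea formula and the relative isoperimetric inequality give $\int_{3B_i}(f-s)^+\leq Cs^{1/d}\int_{3B_i}|\nabla f|$. Also $f\leq2(f-s)^++Cs^{1-\theta}q^\theta$ everywhere. Therefore
\[ \int_{3B_i}f\leq\epsilon(\delta)\,\B(f;3B_i)\; , \]
where $\epsilon(\delta)\to0$ as $\delta\to0$. The same holds for $1-f$ on full balls. Adding up, $\int|\chi_A-f|\leq Ck+C\epsilon(\delta)\B(f)$. By Lemma~\ref{continuity}, and since $\B(f)\leq I_M(v)+1$,
\[ I_M(v)\;\leq\;P(A)+C\big||A|-v\big|+C\;\leq\;Ck+C\epsilon(\delta)\,I_M(v)+C\; . \]
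Choose $\delta$ with $C\epsilon(\delta)\leq1/2$.
\end{proof}

\begin{lem}\label{adjust}
If $B_i$ is mixed, there are densities $f^\sigma$, $|\sigma|\leq c$, equal to $f$ outside $4B_i$, such that
\[ \int f^\sigma=v+\sigma,\qquad \B(f^\sigma)+\B(f^{-\sigma})\leq2\B(f)+C\sigma^2 . \]
\end{lem}

\begin{proof}
We claim that either $\int_{3B_i}q\geq c$, or there is a vector field $Z$ supported in $3B_i$ with $\|Z\|_{C^3}\leq1$ and $\int f\dv Z\geq c$. If no constant works, take a sequence of counterexamples in normal coordinates. By Lemma~\ref{local}, a subsequence of the functions converges in $L^1$, while the metrics converge smoothly. The limit has $q=0$ and zero gradient, so it is identically $0$ or $1$. This is impossible for mixed balls.

In the first case use $f+t\zeta q$, with a cutoff $\zeta$ equal to $1$ on $3B_i$, and apply Lemma~\ref{concavity}. In the second let $\varphi_t$ be the flow of $Z$. Then
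\[ \B(f\circ\varphi_{-t})=\int{\rm Jac}\,\varphi_t\;\sqrt{|(d\varphi_t)^{-T}\nabla f|^2+a^2q^{2\theta}}\; , \]
and the first two derivatives of this function of $t$ are bounded by $C\,\B(f;4B_i)\leq C$. The function $\int f\circ\varphi_{-t}$ has derivative at least $c$ at $t=0$ and bounded second derivative. We may thus take it as the parameter.
\end{proof}

\section{Proof of Theorem \ref{split}}\label{sec-split}

The theorem is a consequence of the following proposition.

\begin{prop}\label{descent}
There is $p_0>C_0$ such that, if $I_M(v)>p_0$, then $J(v)=I_M(v)$, and every density with $\int f=v$ and $\B(f)\leq J(v)+1$ satisfies
\begin{equation}\label{remainder}
\B(f)-J(v)\;\geq\;c_1\Big(\int q\Big)^2\Big/\B(f)\; .
\end{equation}
Here $c_1>0$ does not depend on $f$ or $v$.
\end{prop}

\begin{proof}
Take the functions $\eta_j$ and the radius $\rho$ given by property A for $\varepsilon=\gamma/4$. Put $\mu_j=\int\eta_j^2\,d\mu$, and call $j$ \emph{good} if $\int|\nabla\eta_j|^2d\mu\leq\frac\gamma2\mu_j$. The sum of the $\mu_j$ over the other indices is at most $\frac2\gamma\cdot\frac\gamma4\,\mu(M)$. So the good indices carry at least half of $\mu(M)$.

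Let $n$ be a large integer, to be chosen in terms of $\rho$. If $p_0$ is large in terms of $n$ and $\rho$, Lemma~\ref{mixed} provides $2n$ mixed balls with centers more than $2\rho+10$ apart. Divide them into two groups of $n$. The support of each $\eta_j$ meets at most one of the corresponding balls $4B_i$, so it avoids one whole group. We can also color the indices $j$ with $C(\rho)$ colors so that supports of the same color are disjoint. Hence there is a finite set $S$ of good indices, with disjoint supports that all avoid the same group, such that
\[ \mu_S:=\sum_{j\in S}\mu_j\;\geq\;c(\rho)\,\mu(M)\; . \]

Let $\beta_j=\int\eta_jq$ for $j\in S$. Then $\beta_j\leq C(\rho)$, and $\beta_j^2\leq C(\rho)\mu_j$ by (\ref{CS}) and Lemma~\ref{local}. Choosing signs one at a time, we find $\eta=\sum_{S}\pm\eta_j$ such that $\beta=\int\eta q$ satisfies $|\beta|\leq\max\beta_j$. Thus $|\beta|\leq C(\rho)$ and $\beta^2\leq C(\rho)\mu_S$.

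Start from $f\pm t_0\eta q$, and apply Lemma~\ref{adjust} with $\sigma=\mp t_0\beta/n$ in each ball of the avoided group. This is allowed for large $n$. We obtain two densities $g_\pm$ with integral $v$. All modifications take place on disjoint sets, so Lemmas \ref{concavity} and \ref{adjust} give
\[ 2J(v)\;\leq\;\B(g_+)+\B(g_-)\;\leq\;2\B(f)-t_0^2\Big(\gamma-\frac{C(\rho)}n\Big)\mu_S\; . \]
Fix $n$ so that the parenthesis is at least $\gamma/2$. Then $\B(f)-J(v)\geq c_1\mu(M)$, and (\ref{remainder}) follows from (\ref{CS}).

Now let $f_k$ be a minimizing sequence for $J(v)$. By (\ref{remainder}), $\int q_k\to0$. For $s\in[\epsilon,1-\epsilon]$ we have $|\chi_{\{f_k>s\}}-f_k|\leq q_k/\epsilon$, so the volumes of these superlevel sets tend to $v$ uniformly. The profile is continuous at $v$ by Lemma~\ref{continuity}. The coarea formula gives $J(v)\geq(1-2\epsilon)I_M(v)$ for every $\epsilon>0$.
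\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
With our normalization, $\pi^{-1}(\Om)$ has the volume and perimeter of $\Om$. Thus $I_Y\leq I_M$. Suppose that $I_M(v)>p_0$, $|E|=v$ and $P(E)\leq I_M(v)$. Take the densities $f_k$ of Lemma~\ref{average}, with integrals $v_k\to v$. For large $k$ we have $\B(f_k)\geq J(v_k)=I_M(v_k)$, and $I_M(v_k)\to I_M(v)$. Therefore $P(E)=I_M(v)$, which proves the equality of the profiles. Moreover $\B(f_k)-J(v_k)\to0$, and (\ref{remainder}) gives $f_E(1-f_E)=0$ almost everywhere. This means that $E=\pi^{-1}(\Om)$, where $|\Om|=v$ and $P(\Om)=I_M(v)$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
Homogeneous manifolds have finite asymptotic dimension \cite{CG}, hence property A. The groups in (a) have property A as well \cite{NY,GHW}. In all these cases $I_M(v)\to\infty$, by \cite{Pi} and \cite{CS} respectively.

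For (b), apply the theorem to $M'=\varepsilon^{-1}M$. These manifolds have uniformly bounded geometry and a common doubling constant. Normalizing the functions $(1-\dist(\cdot,z_j)/\rho)^+$ of a $\rho/2$-net gives $\sum|\nabla\eta_j|^2\leq C/\rho^2$. So $p_0$ does not depend on $\varepsilon$. Finally, the inequality $I_{M'}(v)\geq c\min(v,|M'|-v)^{1-1/d}$ is scale invariant.
\end{proof}

\section{A special surface}\label{sec-surface}

In this section we prove Theorem~\ref{expander}. Glue copies of a fixed pair of pants along cubic expander graphs, and remove two fixed discs from each resulting surface (only one from the first). We obtain compact surfaces $M_j$, of uniformly bounded geometry and areas $A_j\to\infty$, and a constant $h_0>0$ such that
\[ P(\Om;\operatorname{int}M_j)\geq h_0\min\big(|\Om\cap M_j|,\,|M_j\setminus\Om|\big)\quad\mbox{for all }\Om\; . \]
We may assume $A_1+\dots+A_{j-1}\leq A_j/4$. Join the $M_j$ in a chain along their boundary circles to get $M$. Put $\Om_j=M_1\cup\dots\cup M_j$ and $v_j=|\Om_j|/2\in[A_j/2,5A_j/8]$.

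A set of area $v_j$ has area at least $A_j/4$ in the pieces $M_i$ with $i\geq j$, and it fills at most $5/8$ of each of them. Hence $I_M(v_j)\geq\frac3{20}h_0A_j$. Let $X$ be a circle of length $20/h_0$, and let $E$ be the product of a half circle with $\Om_j$. Then $|E|=|X|\,v_j$ and
\[ \frac{P(E)}{|X|}\;\leq\;\frac{2|\Om_j|}{|X|}+C\;\leq\;\frac18h_0A_j+C\; , \]
which is less than $I_M(v_j)$ for large $j$.

\section{Calibration}\label{sec-calibration}

From now on $M=G/K$ is as in Theorem~\ref{profile}, and constants depend only on $M$. In this section we solve, up to a small error, a weighted isoperimetric problem in $\fa$. For $F\subset\fa$ and a vector field $W$, write
\[ \fm(F)=\int_Fe^{\omega},\qquad \fp(F)=\int_{\partial^*F}e^\omega,\qquad \dv_\omega W=\dv W+\omega(W)\; . \]
Identify $\fa$ with its dual and put ${\bf e}=\omega/h$. Let $y=y(\xi)$ be the orthogonal projection to $\fa_0=\ker\omega$. We regard $\phi$ as a function on $\Delta_0=y(\Delta)$. This open simplex contains $0$, because $\omega\in\fa^+$. The truncated chamber
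\[ {\mathcal C}_\ell=\{\xi\in\overline{\fa^+}:\omega(\xi)\leq\ell\} \]
projects onto $\ell\,\overline\Delta_0$.

\begin{lem}\label{calibration}
There is $\ell_0>0$ such that for each $\ell\geq0$ there is a Lipschitz unit vector field $W=b(y)+\sqrt{1-|b|^2}\,{\bf e}$, with $b\in\fa_0$ and $|b|\leq1/4$, satisfying
\[ \dv_\omega W\geq h+\frac\kappa{(\ell+\ell_0)^2}\ \mbox{ on }{\mathcal C}_\ell,\qquad \dv_\omega W\geq-1\ \mbox{ on }\fa\; . \]
As $T=\ell+\ell_0\to\infty$, we have $hT\,b(Ty)\to-2\nabla\log\phi(y)$ locally uniformly in $\Delta_0$.
\end{lem}

\begin{proof}
On $T\Delta_0$ the field $u=-\frac2h\nabla\log\phi(\cdot/T)$ satisfies $\dv u=\kappa/T^2+\frac h2|u|^2$. Fix a smooth, compactly supported probability density $\chi$ on $\fa_0$, so spread out that $\int|\nabla\chi|^2/\chi\leq h^2/16$. If $\ell_0$ is large, $b=\chi*u$ is defined on the $2$-neighborhood of $\ell\,\overline\Delta_0$. Let
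\[ \Gamma(y)=\int\chi(y-y')\,|u(y')-b(y)|^2dy'=\chi*|u|^2-|b|^2 . \]
We compute the divergence of $b$ in two ways, as in the Cram\'er--Rao inequality:
\[ \frac\kappa{T^2}+\frac h2\big(|b|^2+\Gamma\big)=\dv b=\int\big\langle\nabla\chi(y-y'),\,u(y')-b(y)\big\rangle\,dy'\leq\frac h4\sqrt\Gamma\; . \]
So $|b|^2\leq\frac12\sqrt\Gamma-\Gamma$, which implies both $|b|\leq1/4$ and $|b|^4\leq\Gamma$. Since $\sqrt{1-x}\geq1-x/2-x^2/2$ on $[0,1]$,
\[ \dv_\omega W=\dv b+h\sqrt{1-|b|^2}\;\geq\;h+\frac\kappa{T^2}+\frac h2\big(\Gamma-|b|^4\big)\;\geq\; h+\frac\kappa{T^2}\; . \]
To define $W$ on all of $\fa$, multiply $b$ by the cutoff $(1-\dist(y,\ell\,\overline\Delta_0))^+$. The remaining claims are immediate.
\end{proof}

Let $F$ be bounded and of finite perimeter, with outer normal $\nu$. Since $1-\langle W,\nu\rangle=\frac12|\nu-W|^2$, the divergence theorem gives
\begin{equation}\label{flat}
\fp(F)\;\geq\;\Big(h+\frac\kappa{(\ell+\ell_0)^2}\Big)\fm(F)-C\,\fm(F\setminus{\mathcal C}_\ell)+\frac12\int_{\partial^*F}|\nu-W|^2e^\omega .
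\end{equation}
In the same way, $\fp(F)-h\,\fm(F)=\frac12\int_{\partial^*F}|\nu-{\bf e}|^2e^\omega$. The sets that nearly achieve equality in (\ref{flat}) give half of Theorem~\ref{profile}.

\begin{lem}\label{upper}
For large $v=e^R$ we have $I_M(v)/v\leq h+\kappa/R^2+C\log R/R^3$.
\end{lem}

\begin{proof}
For large $T$ put $\ell=T-A\log T$ and
\[ F=\big\{\xi:\ y\in\ell\Delta_0,\ \ T-4\log T<\omega(\xi)<T+2\log\phi(y/\ell)\big\}\; . \]
If the constant $A$ is large, every positive root is at least $2\log T$ on $F$. The density of polar coordinates is a multiple of $\prod\sinh^{m_\alpha}\alpha$, see \cite{He}. On $F$ it is thus $c_0e^\omega(1+O(T^{-4}))$. Since the flat meets the $K$-orbits orthogonally, the volume and perimeter of $K\exp(F)o$ are $c_0\fm(F)$ and $c_0\fp(F)$, up to factors $1+O(T^{-4})$. With $\phi_\ell=\phi(\cdot/\ell)$,
\begin{align*}
\fm(F)&=h^{-1}e^T\ell^{r-1}\big(1+O(T^{-4})\big),\\
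\fp(F)&\leq e^T\int_{\ell\Delta_0}\Big(\sqrt{\phi_\ell^4+4h^{-2}\phi_\ell^2|\nabla\phi_\ell|^2}+T^{-4}\Big)
\leq e^T\ell^{r-1}\Big(1+\frac{2\lambda}{h^2\ell^2}+\frac C{T^4}\Big).
\end{align*}
The volume depends continuously on $T$, and it equals $v$ for some $T=R+O(\log R)$.
\end{proof}

\section{Slices}\label{sec-slices}

In this section we show that a set of volume $e^R$ meets almost all flats of a suitable foliation inside translates of ${\mathcal C}_\ell$, with $\ell\leq R+C\log R$, up to a negligible part. The reason is that a longer slice forces the set to be wide in the directions transverse to the flats, and so to have too much volume.

Let $N$ be the nilpotent subgroup whose Lie algebra is the sum of the negative root spaces, and let $D=\dim N$. We use the horospherical coordinates $(n,\xi)\mapsto n\exp(\xi)o$, see \cite{He}. The flats $\{n\}\times\fa$ are orthogonal to the $N$-orbits, and the volume element is $dn\,d\fm$. For $Z\in{\mathfrak g}_{-\alpha}$, normalized to have unit speed at $o$, the \textbf{$Z$-line} $t\mapsto(n\exp tZ,\xi)$ has speed $e^{\alpha(\xi)}$.

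Let $E\subset M$ be bounded and of finite perimeter. Put $E_n=\{\xi:(n,\xi)\in E\}$, and let $\nu_\fa$ be the component of the normal along the flats. We use two consequences of the slicing theory of BV functions \cite[Section 3.11]{AFP}. First,
\[ h|E|\;\leq\;P_\fa(E):=\int_N\fp(E_n)\,dn=\int_{\partial^*E}|\nu_\fa|\;\leq\;P(E)\; . \]
Second, almost every $Z$-line meets $E$ in finitely many intervals. The unit field along these lines preserves volume, so the union of the intervals of length less than $s$ has volume at most $sP(E)$.

Let $R$ be large and $\Lambda=\lceil R^4\rceil$. Tile $\fa$ by cubes $Q$ of side $\Lambda$. A \textbf{slice} is a pair $z=(n,Q)$ such that $F_z=E_n\cap Q$ has positive \textbf{mass} $\fm(F_z)$. We write $dz$ for the product of $dn$ with counting measure, so the total mass is $|E|$. Averaging over translations of the tiling, we can arrange that
\begin{equation}\label{grid}
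\int\fp(F_z)\,dz\;\leq\;P_\fa(E)+2r|E|/\Lambda\; .
\end{equation}

\begin{defn}
Let $\alpha_1,\dots,\alpha_r$ be the simple roots. Put $k_0=\lfloor\log\fm(F_z)\rfloor$, and let $k_i$ be the largest integer with $\fm(F_z\cap\{\alpha_i<k_i\})\leq\fm(F_z)/\Lambda$. The \textbf{type} of $z$ is $(k_0,\dots,k_r)$. Define $\xi_z\in\fa$ by $\alpha_i(\xi_z)=k_i$. The \textbf{center}, \textbf{size} and \textbf{core} of $z$ are
\[ p(z)=n\exp(\xi_z)o,\quad \ell(z)=k_0+r\log\Lambda-\omega(\xi_z),\quad F'_z=F_z\cap\big(\xi_z+{\mathcal C}_{\ell(z)}\big)\; . \]
\end{defn}

\begin{prop}\label{slices}
There is a set $S$ of slices with nonempty cores such that:
\begin{enumerate}
\item $|E|-\int_S\fm(F'_z)\,dz\leq CR^{-4}P(E)$.
\item For each $z\in S$, the slices $z'$ with $\dist(p(z'),p(z))\leq D$ have total mass at least $R^{-C}e^{\ell(z)}$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf The cores are large.} Divide $Q$ into unit cubes. If one of them meets the half-space $\{\omega>k_0+r\log\Lambda\}$, its intersection with $F_z$ has Lebesgue measure at most $C\Lambda^{-r}$. By the relative isoperimetric inequality, this measure is at most $C/\Lambda$ times the perimeter of $E_n$ inside that cube. The rest of $F_z\setminus F_z'$ has mass at most $r\,\fm(F_z)/\Lambda$, by the choice of the $k_i$. Hence
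\begin{equation}\label{core}
\int\fm(F_z\setminus F'_z)\,dz\leq CP(E)/\Lambda\; .
\end{equation}
Let $S_0$ be the set of slices with nonempty core. For fixed $Q$, each of $k_0,\dots,k_r$ ranges on $S_0$ over an interval of length $C\Lambda$. So there are at most $C\Lambda^{r+1}$ types.

{\bf Refinement.} The spaces ${\mathfrak g}_{-\alpha_i}$ generate the Lie algebra of $N$. Choose normalized vectors $Z_j\in{\mathfrak g}_{-\alpha_{i(j)}}$, $1\leq j\leq D$, as in Lemma~\ref{flows} of the Appendix. Put $\delta=\Lambda^{-r-5}$. Define $S_j$ as the set of $z=(n,Q)\in S_{j-1}$ for which
\[ \big\{t\in[-1,1]:\ \big(n\exp(te^{-k_{i(j)}}Z_j),\,Q\big)\mbox{ is in }S_{j-1}\mbox{ and has the type of }z\big\} \]
has measure at least $\delta$. We claim that $S_{j-1}\setminus S_j$ has total mass at most $CP(E)/\Lambda$.

Write $i=i(j)$. Fix $Q$ and a type, and let $A$ be the set of $n$ such that $(n,Q)\in S_{j-1}\setminus S_j$ has this type. On a curve $t\mapsto n\exp tZ_j$, each parameter interval of length $e^{-k_i}$ meets $A$ in measure at most $\delta e^{-k_i}$. Let $E^s\subset E$ be the union of the intervals of $Z_j$-lines of length less than $\Lambda^{-2}$, so that $|E^s|\leq\Lambda^{-2}P(E)$. Where $\alpha_i(\xi)<k_i+1$, every other interval has parameter length at least $\Lambda^{-2}e^{-k_i-1}$. Therefore $A$ occupies a fraction at most $4\delta\Lambda^2$ of it, and
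\[ \big|\{(n,\xi)\in E\setminus E^s:\ n\in A,\ \xi\in Q,\ \alpha_i(\xi)<k_i+1\}\big|\leq4\delta\Lambda^2\,|E\cap(N\times Q)|\; . \]
On the other hand, by the maximality of $k_i$, the region $\{\alpha_i<k_i+1\}$ contains a fraction at least $1/\Lambda$ of the mass of each slice. Summing over types and cubes,
\[ \frac1\Lambda\int_{S_{j-1}\setminus S_j}\fm(F_z)\,dz\;\leq\;\Lambda^{-2}P(E)+C\Lambda^{r+3}\delta\,|E|\;\leq\;C\Lambda^{-2}P(E)\; . \]
This proves the claim. Together with (\ref{core}), it gives statement (1) for $S=S_D$.

{\bf Volume.} Let $z=(n,Q)\in S_D$ and $g=\exp\xi_z$. Move along $Z_D$ into $S_{D-1}$, then along $Z_{D-1}$ into $S_{D-2}$, and so on. Since $g\exp(tZ_j)g^{-1}=\exp(te^{-k_{i(j)}}Z_j)$, the point reached is $n'=ng\Psi(t)g^{-1}$, with $\Psi$ as in Lemma~\ref{flows}. By Fubini's theorem, $z'=(n',Q)$ is a slice of the type of $z$ for a set of $t\in[-1,1]^D$ of measure at least $\delta^D$. Conjugation by $g$ multiplies Haar measure by $e^{-\omega(\xi_z)}$. By Lemma~\ref{flows}, these points $n'$ fill a set of measure at least $R^{-C}e^{-\omega(\xi_z)}$. Each $z'$ has mass at least $e^{k_0}$, and its center $ng\Psi(t)o$ is within distance $D$ of $p(z)=ngo$. This is statement (2).
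\end{proof}

\section{Proof of Theorems \ref{profile} and \ref{shape}}\label{sec-main}

Isoperimetric regions of every volume exist in a homogeneous space, and they are bounded \cite{Mo}. Let $E$ be one of large volume $v=e^R$. By Lemma~\ref{upper}, $P(E)\leq2hv$. Apply Proposition~\ref{slices}. Its second statement gives $R^{-C}e^{\ell(z)}\leq v$, so for a suitable constant $C_1$
\[ \ell(z)+\ell_0\;\leq\;L:=R+C_1\log R\qquad\mbox{for all }z\in S\; . \]
With the constant $C$ of (\ref{flat}), define
\[ {\mathcal D}(z)=\fp(F_z)-\big(h+\kappa/L^2\big)\fm(F_z)+C\,\fm(F_z\setminus F'_z)\; . \]
A translation multiplies $\fm$ and $\fp$ by the same factor, so (\ref{flat}) applies with vertex $\xi_z$. We use it with $\ell=\ell(z)$ and with $\ell=L-\ell_0$. If $W_z$ is the translated field of the second case, then for $z\in S$
\begin{equation}\label{defect}
{\mathcal D}(z)\geq\Big(\frac\kappa{(\ell(z)+\ell_0)^2}-\frac\kappa{L^2}\Big)\fm(F_z)\geq0,\qquad
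{\mathcal D}(z)\geq\frac12\int_{\partial^*F_z}|\nu-W_z|^2e^\omega .
\end{equation}
By (\ref{grid}) and the first statement of Proposition~\ref{slices},
\[ P_\fa(E)\;\geq\;\big(h+\kappa/L^2\big)v-CR^{-4}v+\int_S{\mathcal D}\,dz\; . \]
This and Lemma~\ref{upper} prove the expansion of $I_M$. They also give
\begin{equation}\label{excess}
P(E)-P_\fa(E)+\int_S{\mathcal D}\,dz\;\leq\;Cv\log R/R^3 .
\end{equation}

Let $H$ be the mean curvature of $\partial^*E$, that is, the sum of its principal curvatures. View ${\bf e}$ as a vector field on $M$. It is a gradient with divergence $h$, and its covariant derivative is bounded and vanishes along the flats. The first variation formula reads
\[ H\,h\,v=h\,P(E)-\int_{\partial^*E}\langle\nabla_\nu{\bf e},\nu\rangle\; . \]
The integrand is bounded by $C(1-|\nu_\fa|^2)\leq2C(1-|\nu_\fa|)$. By (\ref{excess}) we get $H=P(E)/v+O(\log R/R^3)$, and Theorem~\ref{profile} is proved.

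\medskip

We pass to Theorem~\ref{shape}, and allow constants to depend on $\tau$. By Markov's inequality there is $S'\subset S$, whose cores have total mass at least $(1-\tau)v$, on which
\[ {\mathcal D}(z)\leq C\,\fm(F_z)\log R/R^3,\qquad \fm(F_z\setminus F_z')\leq CR^{-4}\fm(F_z)\; . \]
For $z\in S'$ it follows that $\fp(F_z)\leq(h+CR^{-2})\fm(F_z)$. By (\ref{defect}) we also have $\ell(z)\geq R-C\log R$.

\begin{lem}\label{law}
Let $z\in S'$, and let $\xi$ be distributed in $F_z'$ according to $\fm$. As $v\to\infty$ the law of $(\xi-\xi_z)/R$ converges to $\phi^2$ on $\Delta$, uniformly in $E$ and $z$.
\end{lem}

\begin{proof}
Consider any sequence of such slices with $v\to\infty$. The part of $F'_z$ where $\omega(\xi-\xi_z)\leq\ell(z)-t$ has mass at most $CL^{r-1}\Lambda^re^{k_0-t}$. This is $o(\fm(F_z))$ when $t$ is a large multiple of $\log R$. Hence $\omega(\xi-\xi_z)/R\to1$ in probability.

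It remains to study the density $\sigma$ of $x=y(\xi-\xi_z)/L$, for which we may use $F_z$ in place of $F_z'$. Given a smooth compactly supported field $\psi$ on $\fa_0$, put $U(\xi)=\psi(x)$. Then $U\perp{\bf e}$ and $\dv_\omega U=L^{-1}\dv\psi$, so
\[ \Big|\int\sigma\dv\psi\Big|\;\leq\;\frac{L\sup|\psi|}{\fm(F_z)}\int_{\partial^*F_z}|\nu-{\bf e}|\,e^\omega\;\leq\;C\sup|\psi|\; . \]
Here we used Cauchy--Schwarz and $\fp(F_z)-h\,\fm(F_z)\leq CR^{-2}\fm(F_z)$. So the densities $\sigma$ are bounded in BV, and their mass outside $\Delta_0$ tends to zero. A subsequence converges in $L^1$ to a probability density $\sigma_\infty$ on $\Delta_0$.

Now use the field $U-\langle U,b\rangle(1-|b|^2)^{-1/2}{\bf e}$, which is orthogonal to $W_z$. The same computation and (\ref{defect}) give, with $b$ evaluated at $Lx$,
\[ \Big|\int\sigma\Big(\dv\psi-\frac{hL\langle\psi,b\rangle}{\sqrt{1-|b|^2}}\Big)\Big|\;\leq\;C\sup|\psi|\,\sqrt{\frac{\log R}R}\; . \]
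By the last statement of Lemma~\ref{calibration}, $\nabla\sigma_\infty=2\sigma_\infty\nabla\log\phi$ in $\Delta_0$. Therefore $\sigma_\infty=\phi^2$.
\end{proof}

Among the centers $p(z)$, $z\in S'$, choose a maximal family $\{p_j\}$ with mutual distances greater than $2D$. By Proposition~\ref{slices}, the slices centered within distance $D$ of $p_j$ have total mass at least $R^{-C}v$. These sets of slices are disjoint, so there are at most $R^C$ points $p_j$. Assign each $z\in S'$ to the first $p_j$ within distance $2D$ of $p(z)$. Let $E_j$ be the union of the cores assigned to $p_j$, and discard it if it has volume zero.

If $x=(n,\xi)$ is in the core of $z$, then $\vec d(p(z),x)=\xi-\xi_z\in{\mathcal C}_L$. The vector distance is $1$-Lipschitz in each variable, so $\vec d(p_j,x)$ differs from this by at most $2D$. This gives statement (1) of Theorem~\ref{shape}, and Lemma~\ref{law} gives statement (2). The proof is complete.

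\section*{Appendix: products of flows}

We prove here the estimate used in Section~\ref{sec-slices}. Its first step is Krener's argument \cite{Kr}.

\begin{lem}\label{flows}
Let $N$ be a simply connected nilpotent Lie group of dimension $D$, and fix a set of generators of its Lie algebra. One can choose $Z_1,\dots,Z_D$ among them, with repetitions allowed, so that the map
\[ \Psi(t)=\exp(t_DZ_D)\cdots\exp(t_1Z_1) \]
satisfies $|\Psi(\Theta)|\geq c\,|\Theta|^C$ for all Borel sets $\Theta\subset[-1,1]^D$.
\end{lem}

\begin{proof}
Suppose that a product of $k<D$ factors is an immersion at some point, so that it parametrizes a piece of a $k$-dimensional submanifold. The generators, viewed as left invariant fields, cannot all be tangent to this piece, since then all their brackets would be. Multiplying on the right by the flow of one that is somewhere transverse raises the rank to $k+1$. After $D$ steps we have a map $\Psi$ whose Jacobian is not identically zero.

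In exponential coordinates $\Psi$ is polynomial and Haar measure is Lebesgue measure. For a nonzero polynomial, the subset of the cube where its modulus is at most $s$ has measure at most $Cs^{1/C}$. Hence $|{\rm Jac}\,\Psi|\geq c\,|\Theta|^C$ on at least half of $\Theta$. By B\'ezout's theorem, the number of preimages of a point at which the Jacobian does not vanish is uniformly bounded. The area formula gives the result.
\end{proof}

\end{document}
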